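# The Static–Dynamic Fluctuation-Dissipation Relation in Diluted Finite Dimensional Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the off-equilibrium response of a nearest neighbour Ising spin glass is fixed by its equilibrium overlap distribution. The model has Gaussian couplings, an arbitrarily weak Gaussian random field and percolating vacancies. The dimension $d\ge2$ and the temperature $T>0$ are arbitrary. A uniform field $h$ is switched on at time $t_w$ after a quench. For large $t_w$ and then small $h$, and uniformly in time, $Tm/h$ equals the spatial average of $S(C_{\rm loc})$. Here $S$ is the doubly integrated overlap distribution and $C_{\rm loc}$ is the coarse-grained two-time correlation. No multi-spin perturbation is added. Stochastic stability, ultrametricity and the existence of a function $X(C)$ are not assumed.

## 1 Introduction

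A spin glass at low temperature relaxes very slowly, and its response to a field is then not given by the fluctuation-dissipation theorem (FDT). For mean field models, Cugliandolo and Kurchan [1] described the violation by a function $X(C)$ of the two-time correlation. They related it to the function $x(q)$ of the equilibrium theory.

Marinari, Parisi, Ricci-Tersenghi and Ruiz-Lorenzo [2] tested this link in three and four dimensions. They switched on a small uniform field $h$ at time $t_w$ and found numerically that the magnetization obeys

$$\frac{T\,m(t)}{h}\simeq S\big(C(t,t_w)\big),\qquad S(C)=\int_C^1x(q)\,dq .\tag{1}$$

The main theoretical support for (1) is the argument of Franz, Mézard, Parisi and Peliti [3]. It adds multi-spin interactions to the Hamiltonian and compares their static and long-time values. It assumes that $X(C)$ exists, that a factorization of correlations and responses holds uniformly in time, and that the perturbation can be removed at the end (stochastic stability).

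Later work showed that the correlation is heterogeneous in space [4], proposed local versions of (1) [5, 6], and tested finite-time versions numerically [7]. The rigorous results that we know of are static. Ultrametricity holds after a generic perturbation [8], and it holds locally without perturbation when $d\to\infty$ [9]. We know of no proof of a relation like (1) for a spin glass in fixed dimension.

In this paper we prove such a relation, at all times, for the site diluted model

$$\mathcal H=-\sum_{\langle xy\rangle}\eta_x\eta_yJ_{xy}\sigma_x\sigma_y-\sum_x\eta_xJ_x\sigma_x ,\qquad x\in\mathbb Z^d .\tag{2}$$

All the disorder variables $D=(\eta,J)$ are independent. The $J_{xy}$ are standard Gaussians, and the $J_x$ are centred Gaussians of variance $\Delta^2>0$. A site is occupied ($\eta_x=1$) with probability $p>0$. We assume that the vacancies percolate:

$$1-p>p_c^{\rm site}(\mathbb Z^d).\tag{3}$$

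For $d\ge3$ this includes $p=1/2$, where the occupied sites percolate too [10]. For convenience we keep a free spin on each vacant site.

The proof has two parts. We first express the response through the overlap of the running configuration with an equilibrium replica of the configuration at time $t_w$. We then compute this overlap by ultrametricity, which we need for configurations that are not Gibbs replicas of one another. The vacancies make this possible: filling a finite piece of the vacant cluster is an allowed change of the disorder, and it can imitate a weak multi-spin interaction.

Section 2 states the result. Sections 3 and 4 contain the equilibrium and off-equilibrium parts of the proof. Section 5 gives the conclusions.

## 2 Analytical Results

Write $\beta=1/T$ and $\mathbb E'=\mathbb E[\,\cdot\,|\,\eta_0=1]$. The overlap of two configurations in a cube $\Lambda_\ell$ of side $\ell$ is

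$$R_\ell(\sigma,\rho)=\frac1{p\,\ell^d}\sum_{x\in\Lambda_\ell}\eta_x\sigma_x\rho_x .$$

For the statics, take the disorder averaged law of $R_\ell$ for two equilibrium replicas on a torus of side $L$. Let $L\to\infty$ along a sequence for which these laws converge, and then let $\ell\to\infty$. Call the limit $P$. Let $\bar q$ be its mean, let $q_{\min}$ and $q_{\max}$ be the ends of its support, and put $x(q)=P([-1,q])$. We define

$$S(C)=1-\int\max(C,q)\,P(dq),$$

which agrees with (1) for $C\le1$. The function $S$ is concave, with slopes in $[-1,0]$. It equals $1-C$ for $C\ge q_{\max}$, and it takes its maximum $1-\bar q$ exactly on $C\le q_{\min}$.

For the dynamics, start the infinite system from independent uniform spins and run the heat bath dynamics, at rate one per site. At time $t_w$ add $-h\sum_x\eta_x\sigma_x$ to $\mathcal H$. In this run we measure

$$m(t)=\mathbb E'\sigma_0(t),\qquad C_\ell(t,t_w)=R_\ell\big(\sigma(t_w),\sigma(t)\big),\qquad C(t,t_w)=\mathbb E\,C_\ell(t,t_w).$$

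The local correlation $C_\ell$ is a random variable, and its mean $C$ does not depend on $\ell$.

**Theorem.** *Assume (3), and let $T>0$ and $\Delta>0$.*

*(a) The limit $P$ exists and does not depend on the sequence of tori.*

*(b) The response is given at all times by*

$$\lim_{\ell\to\infty}\ \limsup_{h\to0}\ \limsup_{t_w\to\infty}\ \sup_{t\ge t_w}\left|\frac{T\,m(t)}h-\mathbb E\,S\big(C_\ell(t,t_w)\big)\right|=0 .\tag{4}$$

*(c) For every $t_w$, $\ \lim_{h\to0}\lim_{t\to\infty}T\,m(t)/h=1-\bar q$.*

Since $S$ is concave with slopes in $[-1,0]$, (4) gives, in the same limit,

$$-o(1)\ \le\ S(C)-\frac{T\,m}{h}\ \le\ \tfrac12\,\mathbb E|C_\ell-C|+o(1).\tag{5}$$

So the static curve is an upper bound for the dynamic one, and (1) holds whenever the local correlation is self-averaging. In general, (4) gives the exact correction due to heterogeneity.

By (b) and (c), at late times $C_\ell\le q_{\min}+o(1)$ with high probability. The correlation $C$ therefore passes through the whole interval $(q_{\min},1]$. In particular (4) covers the region where FDT is violated.

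## 3 Equilibrium Results

A gauge transformation multiplies $\sigma_x$ and $J_x$ by a sign $\epsilon_x$, and $J_{xy}$ by $\epsilon_x\epsilon_y$. An *$n$-family* is a joint law of $D$ and $n$ configurations $\omega=(\sigma^1,\dots,\sigma^n)$ that has the prescribed law of $D$ and is invariant under translations and gauge transformations. The words *invariant* and *ergodic* refer to both symmetries together.

The $n$-families form a compact convex set in the weak topology. By the ergodic theorem the overlaps $R=\lim_\ell R_\ell$ exist almost surely. They form a positive semidefinite matrix with unit diagonal.

We often use the following remark. If the law of $Y$ is fixed along a weakly convergent sequence, then $\mathbb E[f(Y)F]$ converges for every integrable $f$ and bounded continuous $F$. To see this, approximate $f$ in $L^1$ by continuous functions.

Let $\psi=\lim L^{-d}\,\mathbb E\log Z$ be the pressure. With $\mathrm H$ the Shannon entropy and $e$ the mean energy per site, put

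$$\Phi(\omega)=\lim_{\Lambda}\frac{\mathrm H(\omega_\Lambda\,|\,D)}{|\Lambda|}-\beta\sum_ae(\sigma^a).$$

We use these standard facts [11–13]:

- $\Phi$ is affine and upper semicontinuous.
- Its maximum is $n\psi$, and is attained by every limit of $n$ torus replicas.
- $\Phi(\omega,\rho)=\Phi(\omega)+\Phi(\rho|\omega)$. In the last term the entropy of $\rho_\Lambda$ is conditioned on $D$ and on all of $\omega$. Conditioning on $D$ and $\omega_\Lambda$ gives the same limit.

A family with $\Phi=n\psi$ is an *equilibrium family*. The facts above have two consequences.

**(E1)** Subfamilies of an equilibrium family are equilibrium families. Two equilibrium families that share $\omega$ give an equilibrium family when they are joined independently given $(D,\omega)$.

**(E2)** The equilibrium $n$-families form a closed face. By Choquet's theorem, each is a mixture of ergodic equilibrium families. In an ergodic family the overlaps are constants.

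The first lemma uses the log-concavity of the disorder given a replica. For this idea see [9] and the references there.

**Lemma 1.** *There is only one equilibrium 1-family, $\nu$. In particular it is ergodic.*

*Proof.* A 1-family is determined by the joint law of $\eta$ and the gauge invariant variables $K_x=J_x\sigma_x$ and $K_{xy}=J_{xy}\sigma_x\sigma_y$. Let $G(\eta,K)$ be local and bounded, with bounded first and second derivatives. Let $G_L$ be the sum of its translates on the torus. Let $Z_\lambda$ be the partition function for the weight $e^{-\beta\mathcal H+\lambda G_L}$, and put $\psi_L(\lambda)=L^{-d}\,\mathbb E\log Z_\lambda$.

Draw $D$, and then $\sigma$ with this weight. By gauge invariance, the density of $K$ given $\eta$ is proportional to the Gaussian density times

$$\exp\{\text{linear function of }K+\lambda G_L-\log Z_\lambda(K)\}.$$

The Hessian of $\lambda G_L$ has norm at most $c|\lambda|$, and that of $\log Z_\lambda$ is at least $-c|\lambda|$. For small $\lambda$ the density is therefore uniformly log-concave. The Brascamp–Lieb inequality [14] gives ${\rm Var}(G_L|\eta)\le c'L^d$. This bounds the mean thermal variance of $G_L$, so $\psi_L''\le c'$.

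If $\nu_+$ and $\nu_-$ are equilibrium 1-families, the Gibbs variational inequality gives

$$\lambda\big(\nu_+(G)-\nu_-(G)\big)\le\liminf_L\big[\psi_L(\lambda)+\psi_L(-\lambda)-2\psi_L(0)\big]\le c'\lambda^2$$

for both signs of $\lambda$. Hence $\nu_+(G)=\nu_-(G)$. ∎

For a finite set $B$, let $D_B$ and $\mathcal H_B$ be the disorder variables and the terms of $\mathcal H$ that involve a site of $B$. Write $D_{B^c}$ for the remaining variables. For a probability measure $\Gamma$ on configurations, let $\Gamma_B\propto e^{\beta\mathcal H_B}\Gamma$ be its cavity measure.

The next lemma constructs a metastate [15] relative to other configurations. The proof is a tangent functional argument in the manner of [16].

**Lemma 2.** *Let $(\omega,\rho)$ be an equilibrium family, with $\omega$ possibly empty, and put $Y=(D,\omega)$. There is a random measure $\Gamma$, jointly invariant with $Y$, such that:*

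*(i) $\Gamma$ is a Gibbs measure for $D$, and $\rho$ has law $\Gamma$ given $(Y,\Gamma)$;*

*(ii) for every finite $B$, $\Gamma_B$ is independent of $Y_B$ given $Y_{B^c}$;*

*(iii) if $\tau$ is a second independent sample from $\Gamma$, then $(\omega,\rho,\tau)$ is an equilibrium family.*

We call $\tau$ a *twin* of $\rho$ over $\omega$. Note that $(D,\omega,\tau)$ and $(D,\omega,\rho)$ have the same law.

*Proof.* Fix the law of $Y$. Property (ii) says that

$$\mathbb E\big[F(\Gamma_B)\,\big(f(Y)-\mathbb E[f(Y)|Y_{B^c}]\big)\big]=0$$

for bounded $f$ and continuous $F$. So (i)–(iii) are preserved by mixtures and weak limits. The laws of $(Y,\rho)$ for which $\Gamma$ exists thus form a compact convex set.

Suppose that the given law $\mu$ lies outside this set. By the Hahn–Banach theorem there is a bounded continuous local function $G(Y,\rho)$ whose mean under $\mu$ exceeds its mean under every law in the set. We may take $G$ gauge invariant.

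Tile $\mathbb Z^d$ by cubes $\Lambda$ of side $L$, with a uniformly random offset. Let $\Gamma$ be the product over the cubes of the measures proportional to

$$\exp\Big\{-\beta\mathcal H(\rho)+\lambda\sum_x G_x(Y,\rho)\Big\},\qquad\lambda>0 .$$

Here $G_x$ are the translates of $G$, and only terms contained in the cube are kept. Let $\varphi$ be the mean of the entropy minus $\beta$ times the energy of a cube measure, per site. Then $\varphi\le\psi+o_L(1)$.

Apply the Gibbs variational inequality in a cube, using as competitor the $\mu$-law of $\rho_\Lambda$ given $(D,\omega_\Lambda)$. Since $\Phi(\rho|\omega)=\psi$ under $\mu$, we get

$$\varphi+\lambda\,\mathbb E_\Gamma G\ \ge\ \psi+\lambda\,\mu(G)-o_L(1).$$

Hence $\mathbb E_\Gamma G\ge\mu(G)-o_L(1)/\lambda$ and $\varphi\ge\psi-2\lambda\|G\|_\infty-o_L(1)$.

Take a limit point as $L\to\infty$ and then $\lambda\to0$. With two samples from $\Gamma$ we have $\Phi(\omega,\rho,\tau)\ge\Phi(\omega)+2\varphi-o_L(1)$, so (iii) holds in the limit by semicontinuity.

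A fixed $B$ lies well inside a cube with probability tending to one. Removing the boundedly many $G_x$ that involve $B$ changes $\Gamma$ by a factor $e^{O(\lambda)}$. After this removal, $\Gamma$ satisfies the Gibbs equations in $B$, and $\Gamma_B$ does not depend on $Y_B$. So (i) and (ii) hold in the limit.

The limit thus belongs to the set, and it gives $G$ a mean of at least $\mu(G)$. This is a contradiction. ∎

Order an equilibrium family as $\sigma^1,\dots,\sigma^n$, and let $\Gamma^a$ be a measure for $\sigma^a$ over its predecessors. We sample $\Gamma^1,\sigma^1,\Gamma^2,\sigma^2,\dots$ in turn, with $\Gamma^a$ depending only on $D$ and the earlier configurations.

Let $D'$ differ from $D$ only in $D_B$, and put $\zeta=e^{-\beta(\mathcal H_{D'}-\mathcal H_D)}$. By (ii), replacing $D$ by $D'$ does not change the rule for drawing $\Gamma^a_B$. By (i), it multiplies the law of $\sigma^a$ given $\Gamma^a_B$ by $\zeta/\Gamma^a(\zeta)$. Therefore

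$$\mu(d\omega\,|\,D')=\mathbb E\Big[\prod_{a=1}^n\frac{\zeta(\sigma^a)}{\Gamma^a(\zeta)}\,\Big|\,D,\omega\Big]\ \mu(d\omega\,|\,D).\tag{6}$$

This gives a version of the conditional law that is continuous in $D_B$ and has the same null sets for all values of $D_B$. An almost sure identity that is continuous in $D_B$ therefore holds, almost surely, for *all* finite modifications $D'$ at once.

We now use the vacancies. By (3) there is an infinite vacant cluster, and it is unique [17]. Call an occupied site *accessible* if it is adjacent to an infinite vacant cluster. For a pair $(\rho,\tau)$, let $\mathcal A$ be the $\sigma$-field generated by $D$, $\rho$ and the values of $\tau$ at the accessible sites.

**Lemma 3.** *If two equilibrium 2-families agree on $\mathcal A$, they give the same law to $R(\rho,\tau)$.*

*Proof.* We first show that they give the same $\mathbb E[\tau_x|D,\rho]$ at every occupied site. For each of them take a measure $\Gamma$ for $\tau$ over $\rho$. For a finite modification $D'$, let $\delta_x(D')$ be the difference between the two values of

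$$\mathbb E\big[\Gamma(\zeta\tau_x)/\Gamma(\zeta)\,\big|\,D,\rho\big].$$

By (ii), this expression is the conditional mean of $\tau_x$ given $(D',\rho)$. So almost surely, for all $D'$, $\delta_x(D')=0$ whenever $x$ is accessible in $D'$. For occupied $x$ and $y$ we also have

$$\partial\delta_x/\partial J'_y=\partial\delta_y/\partial J'_x ,$$

since both sides are $\beta$ times the same difference of covariances.

We argue by induction on the distance $r$ from $x$ to the infinite vacant clusters of $D'$, for all $D'$ simultaneously. The case $r=1$ is the hypothesis. If $r\ge2$, a shortest path from $x$ contains an accessible site $y\ne x$. Then $\delta_y$ vanishes for all values of the fields, so $\delta_x$ does not depend on $J'_y$.

Let $J'_y\to+\infty$. The spin at $y$ freezes, and $\delta_x(D')$ tends to $\delta_x(D'')$. Here $D''$ is obtained by making $y$ vacant and adding $J'_{yz}$ to the field of each neighbour $z$. In $D''$ the distance of $x$ is at most $r-1$. Hence $\delta_x(D')=\delta_x(D'')=0$.

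In particular, two equilibrium 2-families that agree on $\mathcal A$ have the same mean overlap.

Now let $\mu$ be any equilibrium 2-family and put $\xi=R-\mathbb E[R|\mathcal A]$. This variable is invariant, and $|\xi|\le2$. The laws $(1\pm\xi/2)\mu$ are families with average $\mu$, so they are equilibrium families by (E2). They agree on $\mathcal A$, so they have the same mean overlap. This says that $0=\mathbb E[\xi R]=\mathbb E[\xi^2]$.

Thus $R$ is almost surely $\mathcal A$-measurable. Applying this to the average of the two given families proves the lemma. ∎

The next identity is of Ghirlanda–Guerra type [18], but it holds for every equilibrium family. Its proof uses the rare flip of a rigid cluster. The rare flip of a single strongly polarized spin is used for a similar purpose in [9].

**Proposition 4.** *The law $P$ of $R(\rho,\tau^0)$, where $\rho\sim\nu$ and $\tau^0$ is a twin of $\rho$ over the empty family, does not depend on the choice of twin. Let $\sigma^1,\dots,\sigma^n=\rho$ be an equilibrium family, and let $\tau^a$ be a sample from $\Gamma^a$. Then*

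$$\sum_{a=1}^n{\rm Law}\,R(\rho,\tau^a)=P+\sum_{a<n}{\rm Law}\,R(\rho,\sigma^a).\tag{7}$$

*Proof.* Let $\Gamma^0$ be any measure for $\rho$ alone. By Lemma 1 the law of $(D,\rho)$ is $\nu$. We compute its change under $D\to D'$ from (6), once for the whole family and once for $\rho$ alone. Cancelling $\zeta(\rho)$ gives

$$\mathbb E\left[\frac{\prod_{a<n}\zeta(\sigma^a)}{\prod_{a\le n}\Gamma^a(\zeta)}\,\Big|\,D,\rho\right]=\mathbb E\left[\frac1{\Gamma^0(\zeta)}\,\Big|\,D,\rho\right].\tag{8}$$

Let $A$ be a finite set of accessible sites. Choose a finite connected vacant set $B$ containing a neighbour $y(x)$ of each $x\in A$. Define $D'$ as follows.

- Occupy $B$, and give the bonds inside $B$ a value $M>0$.
- Give each bond $\langle x\,y(x)\rangle$ a value $j_x$, and all other bonds leaving $B$ the value $0$.
- Put a field $v$ on one site of $B$, and no field on the others.
- Replace $J_x$ by $J_x-j_x$ for $x\in A$.

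The set $B$ is vacant in $D$. By (i) and (ii), the spins on $B$ are therefore uniform and independent of everything else, in each $\sigma^a$ and under each $\Gamma^a$. So in (8) we may replace $\zeta$ by its average over these spins. Both sides of (8) are homogeneous of degree $-1$ in $\zeta$, so constant factors do not matter.

As $M\to\infty$, the averaged $\zeta$ becomes proportional to

$$e^{-\beta\sum_A j_x\sigma_x}\cosh\beta\Big(v+\sum_A j_x\sigma_x\Big)\ \propto\ 1+e^{-2\beta v}f(\sigma),\qquad f=e^{-2\beta\sum_Aj_x\sigma_x}.$$

Now let $v\to\infty$. The first order of (8) in $e^{-2\beta v}$ is

$$\sum_{a\le n}\mathbb E[f(\tau^a)|D,\rho]=\mathbb E[f(\tau^0)|D,\rho]+\sum_{a<n}\mathbb E[f(\sigma^a)|D,\rho].$$

These functions $f$ span all functions of the spins in $A$. Hence the following two laws agree on $\mathcal A$:

- the uniform mixture of the $n$ pairs $(\rho,\tau^a)$;
- the uniform mixture of $(\rho,\tau^0)$ and the $n-1$ pairs $(\rho,\sigma^a)$.

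All these pairs are equilibrium families, by (iii) and (E1). Lemma 3 gives (7). The case $n=1$ shows that $P$ does not depend on the twin. ∎

*Proof of part (a).* Take a limit point of the joint law of the disorder and the torus Gibbs measure. It satisfies (i)–(iii) with $\omega$ empty. Indeed, on the torus the cavity measure is independent of $D_B$, and two torus replicas converge to an equilibrium family. So the limiting law of $R_\ell$ tends, as $\ell\to\infty$, to the law $P$ of Proposition 4. ∎

We can now find the overlap that enters the response. The passage from duplication to ultrametricity is due to Panchenko [19]. Here the duplication follows directly from (7).

**Proposition 5.** *Let $(\sigma,\rho)$ be an equilibrium family. Let $\tau$ be a twin of $\sigma$ over the empty family, drawn independently of $\rho$ given $(D,\sigma)$. Then $R(\sigma,\tau)$ has law $P$ and is independent of $(D,\sigma,\rho)$, and*

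$$R(\rho,\tau)=\min\{R(\sigma,\rho),R(\sigma,\tau)\}\quad\text{a.s.}\tag{9}$$

*Proof.* The law of $R(\sigma,\tau)$ given $(D,\sigma)$ is an invariant function. It equals $P$ because $\nu$ is ergodic. This proves the first claim. We prove (9) in three steps.

*Duplication.* Let $(\omega,\rho)$ be an ergodic equilibrium family. Suppose that all overlaps of $\rho$ with members of $\omega$ are at most $c$, and that $x(c)>0$. Let $\rho'$ be a twin of $\rho$ over $\omega$. Evaluating (7) on $(c,1]$ gives

$$\Pr\{R(\rho,\rho')>c\}\le1-x(c)<1 .$$

Decompose $(\omega,\rho,\rho')$ by (E2). In almost every component, both $(\omega,\rho)$ and $(\omega,\rho')$ have the original ergodic law. So some ergodic equilibrium family extends ours by a copy $\rho'$ that has the same overlaps with $\omega$ as $\rho$, and $R(\rho,\rho')\le c$.

*Ultrametricity.* Consider an ergodic equilibrium triple with $R_{12}\le R_{13}\le R_{23}$ and $R_{23}\ge q_{\min}$. Fix $c>R_{23}$, so that $x(c)>0$. By repeated duplication, make $k$ copies each of $\sigma^2$ and $\sigma^3$, with all overlaps between distinct members at most $c$.

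Let $\bar\sigma^2$ and $\bar\sigma^3$ be the barycentres of the two groups. In the inner product $R$, their squared norms are at most $c+2/k$ and their product is $R_{23}$. Therefore

$$R_{13}-R_{12}=R(\sigma^1,\bar\sigma^3-\bar\sigma^2)\le\sqrt{2(c-R_{23})+4/k}\,.$$

Letting $k\to\infty$ and $c\downarrow R_{23}$ gives $R_{12}=R_{13}$. By (E2), in any equilibrium triple the two smallest overlaps are almost surely equal whenever the largest is at least $q_{\min}$.

*Ties.* We may assume that $(\sigma,\rho)$ is ergodic, with overlap $c$. The triple $(\sigma,\rho,\tau)$ is an equilibrium family by (E1), and $R(\sigma,\tau)\ge q_{\min}$. So (9) holds when $R(\sigma,\tau)\ne c$. When $R(\sigma,\tau)=c$, we have $R(\rho,\tau)\ge c$.

It remains to show that $\alpha=\Pr\{R(\rho,\tau)>c\}$ vanishes. If $\alpha>0$, then $P$ has an atom at $c$, so $x(c)>0$. Duplicate $\rho$ into $\rho^1,\dots,\rho^k$ with mutual overlaps at most $c$. Draw $\tau$ independently of these given $(D,\sigma)$. The events $\{R(\rho^i,\tau)>c\}$ each have probability $\alpha$, and they are disjoint by ultrametricity. Thus $k\alpha\le1$ for every $k$, a contradiction. ∎

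## 4 Off-Equilibrium Results

Apply to the whole run a gauge transformation with independent uniform signs $g_x$. The uniform field becomes $hg_x$, with $g$ independent of $D$ and of the evolution before $t_w$. The correlation $C_\ell$ is unchanged, and $m(t)=\mathbb E'[g_0\sigma_0(t)]$.

Let $D^h$ be the disorder with fields $J^h_x=J_x+hg_x$, and let $\psi(h)$ be its pressure. Define $\Phi_h$ like $\Phi$, using the energy of $D^h$ and conditioning the entropy on $g$ as well. Then $\Phi_h(\rho|\sigma)\le\Phi_h(\rho)\le\psi(h)$.

We use two standard properties of the heat bath dynamics [20]. In a finite time, influence spreads only a finite distance. Also, every Gibbs measure is reversible.

The first lemma is a uniform version of Holley's theorem on the decay of the free energy [21].

**Lemma 6.** *Start the dynamics for $D^h$, with $|h|\le1$, from a configuration $\sigma$ that is jointly translation invariant with $(D,g)$. Let $\rho$ be the configuration after time $u$. Then*

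$$\Phi_h(\rho|\sigma)\ge\psi(h)-\varepsilon(u),$$

*where $\varepsilon(u)\to0$ as $u\to\infty$, uniformly in $h$ and in the initial law.*

*Proof.* Work first in a cube $\Lambda$ with free boundary, at fixed disorder and fixed initial configuration. Let $\mathcal D(u)$ be the entropy of the current law relative to the Gibbs measure.

Partition $\Lambda$ into cubes $B$ of side $r$. Let $W_B$ be the sum of $|J_{xy}|$ over the bonds leaving $B$. Let $U_B$ be $|B|$ plus the sum of the absolute values of all couplings and fields in $D_B$. Let $\mathcal D_B$ be the mean relative entropy of the conditional laws in $B$, given the other spins.

Cutting the bonds between the cubes, and using the tensorization of entropy for product measures, gives

$$\mathcal D\le\sum_B(\mathcal D_B+3\beta W_B).$$

If $U_B\le U$, the modified logarithmic Sobolev inequality for the finite chain in $B$ bounds $\mathcal D_B$ by a constant $\kappa(r,U,\beta)$ times the entropy production in $B$. These entropy productions add up to $-\mathcal D'$. For every $B$ we also have $\mathcal D_B\le|B|\log2+2\beta U_B$. Gronwall's inequality then gives

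$$\mathcal D(u)\le e^{-u/\kappa}\,\mathcal D(0)+\sum_B\Big[3\beta W_B+\big(|B|\log2+2\beta U_B\big)\mathbf 1_{U_B>U}\Big].$$

Moreover $\mathbb E\,\mathcal D(0)=O(|\Lambda|)$.

At time $u$, the dynamics in $\Lambda$ and in $\mathbb Z^d$ can be coupled so that they differ on $o(|\Lambda|)$ sites on average. Hence $\mathbb E\,\mathcal D(u)/|\Lambda|\to\psi(h)-\Phi_h(\rho|\sigma)$. Finally let $u$, then $U$, then $r$ tend to infinity. ∎

Taking $h=0$ and using Lemma 1, we see that $\Phi(\sigma(t_w))\to\psi$ and that the law of $(D,\sigma(t_w))$ tends to $\nu$.

Under $\nu$, with $\eta_0=1$, let $w(j)$ be the density of $J_0$ given $\sigma$ and the rest of $D$. Differentiating (6) with $n=1$ gives

$$\phi:=-\frac{w'}{w}(J_0)=\frac{J_0}{\Delta^2}-\beta\big(\sigma_0-\mathbb E[\tau_0|D,\sigma]\big),\tag{10}$$

where $\tau$ is a twin of $\sigma$. Since $\int w'=0$, we have $\mathbb E'[\phi\,\sigma_0]=0$, that is,

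$$\mathbb E'[J_0\sigma_0]=\beta\Delta^2(1-\bar q).\tag{11}$$

**Lemma 7.** *The pressure $\psi(h)$ is differentiable for $|h|<\Delta$. If $\Phi_h(\rho)=\psi(h)$, then $\mathbb E'[g_0\rho_0]=\psi'(h)/(\beta p)$. As $h\to0$, this quantity is $\beta h(1-\bar q)+o(h)$.*

*Proof.* For $|h|<\Delta$ the field $J_x^h$ has a symmetric, uniformly log-concave density. As in Lemma 1, the gauge invariant variables $K$ of $D^h$ are uniformly log-concave on the torus, given $\eta$.

Given $(\eta,K)$, the variables $g_x\sigma_x$ are independent, with means $\tanh(hK_x/\Delta^2)$. So the variance of $\sum_x\eta_xg_x\sigma_x$ given $\eta$ is $O(L^d)$. The finite volume pressures thus have locally bounded second derivatives in $h$, and $\psi(h)$ is differentiable.

If $\Phi_h(\rho)=\psi(h)$, then for all $h'$

$$\psi(h')\ge\Phi_{h'}(\rho)=\psi(h)+\beta p\,(h'-h)\,\mathbb E'[g_0\rho_0].$$

This identifies the derivative.

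In a limit of torus Gibbs measures for $D^h$, the mean $\mathbb E'[g_0\rho_0]$ equals $\mathbb E'\tanh(hK_0/\Delta^2)$. As $h\to0$ these states tend to $\nu$, by semicontinuity and Lemma 1. The last claim follows from (11). ∎

*Proof of part (c).* By Lemma 6 and semicontinuity, every limit point of $(D,g,\sigma(t))$ as $t\to\infty$ has $\Phi_h=\psi(h)$. Apply Lemma 7. ∎

The next lemma turns the response into a static average. The replica term in (10) is the analogue of the term that an equilibrium initial condition produces in mean field dynamics [22].

**Lemma 8.** *Let $(D,\sigma)\sim\nu$ be independent of $g$. Suppose that $\rho$ is independent of $(D,g)$ given $(D^h,\sigma)$. Then*

$$\Big|\tfrac1h\,\mathbb E'[g_0\rho_0]-\mathbb E'[\phi\,\rho_0]\Big|\le\varepsilon_1(h),$$

*where $\varepsilon_1(h)\to0$ as $h\to0$, and $\varepsilon_1$ does not depend on $\rho$.*

*Proof.* Regard $\mathbb E[\rho_0|D^h,\sigma]$ as a function $F(j)$ of $J_0^h=j$, with the other variables fixed. Then

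$$\tfrac1h\,\mathbb E'[g_0\rho_0]=\mathbb E'\!\int\frac{w(j-h)-w(j+h)}{2h}\,F(j)\,dj,$$

$$\mathbb E'[\phi\,\rho_0]=-\mathbb E'\!\int\frac{w'(j-h)+w'(j+h)}{2}\,F(j)\,dj .$$

Both kernels tend to $-w'$ in $L^1(dj)$, and both have norm at most $\|w'\|_1$. Since $|F|\le1$ and $\mathbb E'\|w'\|_1=\mathbb E'|\phi|<\infty$, dominated convergence gives the claim. ∎

*Proof of part (b).* Put $\sigma=\sigma(t_w)$ and $\rho=\sigma(t)$. Take subsequential limits of the law of $(D,g,\sigma,\rho)$, first as $t_w\to\infty$ with arbitrary $t\ge t_w$, and then as $h\to0$. We may assume that $t-t_w\to u_h$ in the first limit and $u_h\to u$ in the second, with values in $[0,\infty]$.

Let $\mathcal M$ be the set of all laws $\mu$ of $(D,\sigma,\rho)$ obtained in this way. It is compact, and $(D,\sigma)\sim\nu$ in each of them. The functional

$$\Psi(\mu)=T\,\mathbb E'_\mu[\phi\,\rho_0]$$

is therefore continuous on $\mathcal M$.

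*Step 1: $Tm/h\to\Psi(\mu)$.* Fix $h$ and consider the first limit. If $u_h<\infty$, it is the dynamics for $D^h$ started from $\nu$, and Lemma 8 applies.

If $u_h=\infty$, the limit has $\Phi_h(\rho|\sigma)=\psi(h)$. This follows from Lemma 6, from $\Phi(\sigma(t_w))\to\psi$, and from the semicontinuity of the joint entropy of $(\sigma,\rho)$.

In this case, modify the limit by resampling $(D,g)$ given $(D^h,\sigma)$, independently of $\rho$. This preserves the laws of $(D,g,\sigma)$ and of $(D^h,\sigma,\rho)$. It does not lower the conditional entropy of $\rho$. So the modified law also has $\Phi_h(\rho)=\psi(h)$, and by Lemma 7 it has the same $m$. Lemma 8 applies to the modified law.

Since $D^h-D\to0$, the modification does not change the limit $\mu$ as $h\to0$. Step 1 follows.

*Step 2: $\Psi(\mu)=\mathbb E_\mu S(R(\sigma,\rho))$.* We will see in both cases below that $(D,\rho)\sim\nu$. Then (10) and (11) give

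$$\Psi(\mu)=1-\bar q-\mathbb E\,R(\sigma,\rho)+\mathbb E\,R(\rho,\tau),\tag{12}$$

where $\tau$ is a twin of $\sigma$, independent of $\rho$ given $(D,\sigma)$.

Suppose first that $u=\infty$. At fixed $h$, Lemma 6 and the chain rule give

$$\Phi(\sigma,\rho)\ge\psi+\psi(h)-\varepsilon(u_h)-\beta|h| ,$$

with $\varepsilon(\infty)=0$. So $\mu$ is an equilibrium family, and $(D,\rho)\sim\nu$. Write $R=R(\sigma,\rho)$, and let $q\sim P$ be independent of $R$. By Proposition 5,

$$\Psi(\mu)=1-\mathbb E\big[q+R-\min(R,q)\big]=1-\mathbb E\max(R,q)=\mathbb E\,S(R).$$

Now suppose that $u<\infty$. Then $\rho$ is obtained from $\sigma\sim\nu$ by running the dynamics with $h=0$ for a time $u$. By Lemma 2(i), the law of $\sigma$ given $(D,\tau)$ is a Gibbs measure, so the dynamics preserves it. Hence $(D,\rho)\sim\nu$ and $\mathbb E\,R(\rho,\tau)=\bar q$. Equation (12) becomes $\Psi=1-c$, with $c=\mathbb E\,R(\sigma,\rho)$.

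The overlap $R(\sigma,\rho)$ does not change if the updates at finitely many sites are changed. By Kolmogorov's zero-one law it is a function of $(D,\sigma)$. This function is invariant, so it equals $c$ almost surely.

It remains to check that $c\ge q_{\max}$, since then $S(c)=1-c$. Take an ergodic equilibrium component of $(\sigma,\tau)$, with overlap $q$. Each member is Gibbs given the other, so evolving them independently preserves their joint law. Let $f(D,\sigma)$ be the mean of the spin at the origin after time $u/2$, starting from $\sigma$. By the Cauchy–Schwarz inequality and reversibility,

$$q=\mathbb E'[f(D,\sigma)f(D,\tau)]\le\mathbb E'[f(D,\sigma)^2]=c .$$

The overlaps of the components are distributed according to $P$, so $q_{\max}\le c$.

*Step 3: uniformity in $\ell$.* The overlap $R_{2\ell}$ is an average of translates of $R_\ell$, and $S$ is concave. So along $\ell=2^k$ the continuous functions $\mu\mapsto\mathbb E_\mu S(R_\ell)$ increase to $\mathbb E_\mu S(R)=\Psi(\mu)$. Since $\Psi$ is continuous and $\mathcal M$ is compact, Dini's theorem shows that the convergence is uniform.

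For a general side $\ell'$, tiling by cubes of side $\ell$ gives

$$\mathbb E_\mu S(R_\ell)-O(\ell/\ell')\le\mathbb E_\mu S(R_{\ell'})\le\mathbb E_\mu S(R).$$

The convergence is therefore uniform along all sides.

Finally, fix $\ell$ and choose subsequences that realize the upper limits in (4). By Step 1 their value is at most $\sup_{\mathcal M}|\Psi(\mu)-\mathbb E_\mu S(R_\ell)|$. This tends to zero as $\ell\to\infty$. ∎

## 5 Conclusions

We have proved that, in a nearest neighbour spin glass in fixed dimension, the response to a small field step is determined at all times by the equilibrium overlap distribution and the local correlation. The exact relation is (4). It reduces to the relation (1) of [2] when the local correlation is self-averaging. In general the dynamic curve lies on or below the static one.

The result has three limits.

1. The waiting time goes to infinity before the field goes to zero, and the correlation is measured in the run with the field. The slow relaxation that we describe is the one started by the field step. In [2] the correlation was measured in a separate run without field. We prove nothing about the opposite order of limits.

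2. We need $\Delta>0$ and percolating vacancies, so the undiluted zero field model simulated in [2] is not covered. The vacancies enter only through Lemma 3 and Proposition 4. Without them the response formula (12) still holds, but we cannot prove (9).

3. We do not decide whether $P$ is nontrivial at low temperature.

The theorem holds whatever $P$ is. If $P$ is a single atom, $S$ is the FDT line followed by a horizontal segment. If it is not, FDT is violated at late times by at least $\bar q-q_{\min}$, and (4) describes the whole crossover.
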